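\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\ep}{\varepsilon}
\newcommand{\bm}{\mathbf m}
\newcommand{\bd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Ternary forms and the Weyl bound]{Ternary quadratic forms and the Weyl bound at arbitrary level}
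\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a positive definite integral ternary quadratic form of determinant $D$ represents every locally represented squarefree integer $n\gg D^{13+\ep}$. The exponent drops to $9+\ep$ when $n$ is prime to $D$. The main ingredient is a bound of Weyl strength for Fourier coefficients of half-integral weight cusp forms, valid at every level and with no loss in the level. We deduce it from an inequality of Waldspurger type and an extension of the Conrey--Iwaniec cubic moment to arbitrary level.
\end{abstract}

\maketitle

\section{Introduction}

A positive definite quadratic form need not represent all of the integers that congruences allow. Ramanujan's form $x^2+y^2+10z^2$, for example, represents every positive odd integer locally, yet it misses
\[
3,\ 7,\ 21,\ 31,\ 33,\ \ldots,\ 679,\ 2719.
\]
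This paper concerns the size of such exceptions for a general form in three variables. We first fix some notation and describe what is known.

Let $Q(x)=\frac12x^tAx$, where $A$ is a positive definite symmetric integral $3\times3$ matrix with even diagonal. The determinant of $Q$ is the even integer $D=\det A$. Its level is the least $N\geq1$ for which $NA^{-1}$ is integral with even diagonal. We have $4\mid N\mid 2D$, and $N$ and $D$ have the same prime factors. Let $r(Q,n)$ be the number of $x\in\Z^3$ with $Q(x)=n$. Let $r(\spn Q,n)$ and $r(\gen Q,n)$ be its usual weighted averages over the spinor genus and the genus of $Q$.

By the work of Iwaniec \cite{Iw}, Duke \cite{Du1}, and Duke and Schulze-Pillot \cite{DSP}, a fixed form $Q$ misses only finitely many locally represented squarefree integers. Duke \cite{Du2} made this uniform in $Q$ by proving that every such exception satisfies
\[
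n\ll D^{337}.
\]
The asymptotic formula behind this result was sharpened considerably by Blomer \cite{B1,B2} and Waibel \cite{Wai}. Our first theorem is the following.

\begin{theorem}\label{thm:rep}
For each $\ep>0$ there is a constant $c_\ep$ with the following property. Let $Q$ be a positive definite integral ternary form of determinant $D$. Suppose that $n\geq1$ is primitively represented by $Q$ over $\Z_p$ for all $p$, and that some prime $p\nmid D$ divides $n$ to an odd power. Then $Q$ represents $n$ provided that either
\[
n\geq c_\ep D^{13+\ep},\qquad\text{or}\qquad (n,D)=1\ \text{ and }\ n\geq c_\ep D^{9+\ep}.
\]
\end{theorem}

\begin{remarks}
Both hypotheses on $n$ hold for every locally represented squarefree $n>D$. The second one removes finitely many square classes, which contain all of the spinor exceptions. We use Siegel's theorem, so the constants in this paper are ineffective.

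We do not expect these exponents to be optimal. The forms $x^2+y^2+pz^2$ with $p\equiv1\pmod 8$ prime show that they cannot be less than $1$. On the Lindel\"of hypothesis for quadratic twists of newforms, our argument gives $3$ in place of $9$.
\end{remarks}

Theorem~\ref{thm:rep} comes from an asymptotic formula that holds for all $n$. Let $t=t(n,N)$ be the product of the primes $p\nmid N$ that divide $n$ to an odd power.

\begin{theorem}\label{thm:asym}
Let $Q$ be primitive, of determinant $D$ and level $N$. For all $n\geq1$ we have
\[
r(Q,n)=r(\spn Q,n)+O\big(N^{\frac12}D^{-\frac14}(n,N)^{\frac12}\,n^{\frac14}t^{\frac16}(nN)^\ep\big).
\]
\end{theorem}

In terms of $n$ the error is at most $n^{5/12+\ep}$. This saves $n^{1/12}$ over the main term, whereas the uniform formulas based on Iwaniec's estimate save $n^{1/28}$. Petrow and Young \cite[\S1.2]{PY} reached the exponent $\frac5{12}$ when $N/4$ is odd and squarefree, with an unspecified dependence on $Q$. They also obtained a uniform result for the forms attached to supersingular elliptic curves in characteristic $p$. There they lowered the threshold $p^{18+\ep}$ of Liu, Masri, and Young \cite{LMY} to $p^{12+\ep}$. Those forms have $N\asymp p$ and $D\asymp p^2$, and Theorem~\ref{thm:asym} gives the same threshold for them.

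The error term is a Fourier coefficient of a cusp form. For $k\in\{\frac32,\frac52,\ldots\}$ and $4\mid N$, let $S_k^\flat(N,\eta)$ be the space of cusp forms of weight $k$ and character $\eta$ on $\Gamma_0(N)$ that are orthogonal to the unary theta series. The last condition is vacuous unless $k=\frac32$. For $g$ in this space write
\[
g(z)=\sum_{n\geq1}a_g(n)n^{\frac{k-1}2}e(nz),\qquad
\|g\|^2=\int_{\Gamma_0(N)\backslash\mathcal H}|g(z)|^2y^k\,\frac{dx\,dy}{y^2}.
\]

\begin{theorem}\label{thm:coeff}
Let $N$ be any multiple of $4$ and let $\eta$ be real. For all $g\in S_k^\flat(N,\eta)$ and $n\geq1$,
\[
a_g(n)\ll_{k,\ep}\|g\|\,(n,N)^{\frac12}\,t^{\frac16}(nN)^\ep .
\]
\end{theorem}

Here $g$ need not be a Hecke eigenform, so the theorem also bounds the sum of $|a_g(n)|^2$ over an orthonormal basis. For eigenforms in Kohnen's plus space with $N/4$ odd and squarefree, the exponent $\frac16$ was obtained in \cite{PY} with explicit dependence on $N$. The difficulty outside that space is discussed in \cite{B2,PY}: the explicit versions of Waldspurger's formula lead to newforms whose level is not squarefree.

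We bound the local factors in the period formula of Baruch and Mao \cite{BM} and Qiu \cite{Qiu} without evaluating them. We then sum over a basis by applying H\"older's inequality against a cubic moment, as was done for the plus space in the weight aspect by Andersen and Duke \cite{AD}, and at prime level in \cite{PY}. The moment we need is as follows. For even $\kappa\geq2$, let $H_\kappa(M)$ be the set of normalized newforms of weight $\kappa$, trivial character, and level dividing $M$.

\begin{theorem}\label{thm:cubic}
Let $\chi$ be a real primitive character of conductor $q\geq1$, and let $M$ be any multiple of $q$. Then
\[
\sum_{f\in H_\kappa(M)}L(\tfrac12,f\times\chi)^3\ll_{\kappa,\ep}M^{1+\ep}.
\]
\end{theorem}

The case of odd $M=q$ is due to Conrey and Iwaniec \cite{CI} for $\kappa\geq12$ and to Petrow \cite{Pe} for all $\kappa$, and Young \cite{Y} made it uniform in $\kappa$. Forms of squarefree level were treated in \cite{PY} by means of a Petersson formula for newforms. Hu, Petrow, and Young \cite{HPY} bounded cubic moments over families of squarefull conductor with prescribed local components; see also Nelson \cite{Ne} for an adelic approach.

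\begin{remark}
Petrow and Young \cite[\S1.3]{PY} raise the question of whether the classical Petersson formula suffices for such a moment. The obstacle is that the moment is odd, while oldforms have varying conductors and root numbers. We get around it by treating the three factors differently. One factor is expanded exactly as a very long Dirichlet polynomial, which involves no conductor. Since that factor is nonnegative, the other two may be replaced by an upper bound. After this step we follow the method of \cite{CI}, and show that the length of the long polynomial costs nothing.
\end{remark}

Section~\ref{sec:ternary} deduces Theorems~\ref{thm:rep} and \ref{thm:asym} from Theorem~\ref{thm:coeff} and a bound for norms of theta series. Section~\ref{sec:back} collects the results that we quote. The norm bound is proved in Section~\ref{sec:norm}, Theorem~\ref{thm:cubic} in Section~\ref{sec:cubic}, and Theorem~\ref{thm:coeff} in Section~\ref{sec:proof}. The small positive number $\ep$ may change from line to line, and implied constants depend only on $\ep$ and the weight.

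\section{Ternary forms and cusp forms}\label{sec:ternary}

The theta series $\theta_Q(z)=\sum_n r(Q,n)e(nz)$ is a modular form of weight $\frac32$ on $\Gamma_0(N)$ with a real character $\eta$. Schulze-Pillot \cite{SP} proved that $\theta_Q-\theta_{\spn Q}$ lies in $S^\flat_{3/2}(N,\eta)$, and that $\theta_{\spn Q}-\theta_{\gen Q}$ is a linear combination of unary theta series. The latter are supported on integers $dm^2$ with $4d\mid N$. Hence
\begin{equation}\label{eq:spn}
r(\spn Q,n)=r(\gen Q,n)\qquad\text{if }t>1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
The form $g=\theta_Q-\theta_{\spn Q}$ is a convex combination of differences $\theta_Q-\theta_{Q'}$ with $Q'$ in the genus of $Q$. Theorem~\ref{thm:norm} below therefore gives $\|g\|\ll N^{\frac12+\ep}D^{-\frac14}$. The error term equals $n^{\frac14}a_g(n)$, and we apply Theorem~\ref{thm:coeff}.
\end{proof}

We next consider integers whose local representations are nonsingular.

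\begin{proposition}\label{prop:smooth}
Let $Q$ be primitive and let $t(n,N)>1$. Suppose that for every $p$ there is $v\in\Z_p^3$ with $Q(v)=n$ and $Av\notin 2p\Z_p^3$. Then $Q$ represents $n$ if
\[
n\geq c_\ep\big(N^6D^3(n,N)^4\big)^{1+\ep}.
\]
\end{proposition}

\begin{proof}
Siegel's formula gives $r(\gen Q,n)\asymp\sqrt{n/D}\,\prod_p\beta_p$, where
\[
\beta_p=\lim_{j\to\infty}p^{-2j}\,\#\{x\bmod p^j:Q(x)\equiv n\}.
\]
For $p\nmid nD$ we have $\beta_p=1+(\frac{-2nD}p)p^{-1}$. For any odd $p$, diagonalizing $Q$ modulo $p$ shows that the number of $x\bmod p$ with $Q(x)\equiv n$ and $Ax\not\equiv0$ is either zero or at least $p^2-p$. So $\beta_p\geq1-p^{-1}$ by Hensel's lemma.

For $p=2$, some partial derivative of $Q$ at $v$ is not divisible by $4$. We may change the other two coordinates by arbitrary multiples of $8$ and solve for the remaining one, so $\beta_2\geq2^{-6}$. Siegel's lower bound for $L(1,\chi)$ now yields
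\[
r(\gen Q,n)\gg n^{\frac12}D^{-\frac12}(nD)^{-\ep}.
\]
Since $t\leq n/(n,N)$, the error in Theorem~\ref{thm:asym} is $\ll N^{\frac12}D^{-\frac14}(n,N)^{\frac13}n^{\frac5{12}}(nN)^\ep$. The proposition follows from \eqref{eq:spn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
If $(n,D)=1$, then $Q$ is primitive. The local condition of Proposition~\ref{prop:smooth} holds at $p\mid D$ because $v^tAv=2n$, and at $p\nmid D$ because $v$ is primitive. As $N\leq2D$, this gives the exponent $9$.

In general we use Watson's transformations \cite{Wat}. Give $L=\Z^3$ the bilinear form $\langle x,y\rangle=x^tAy$, and let $L^*$ be the dual lattice. Fix primitive vectors $v_p\in L_p$ with $\langle v_p,v_p\rangle=2n$.

For $p\mid D$, let $p^{e_1},p^{e_2},p^{e_3}$ be the elementary divisors of $A$ at $p$, with $e_1\leq e_2\leq e_3$, and put $E=e_1+e_2+e_3$. As long as $\langle v_p,L_p\rangle\subseteq p\Z_p$, replace $L$ by $L\cap pL^*$ and divide the bilinear form by $p$. The new lattice is integral and its completion contains $v_p$. At other primes the form is only scaled by a unit.

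In a Jordan decomposition of $L_p$, this step multiplies the unimodular component by $p$, keeps the other components, and replaces each $e_i$ by $|e_i-1|$. After $e_3+1$ steps every component would have been multiplied by $p$, which is impossible since $v_p$ is primitive. So the process stops after $j=j_p\leq e_3$ steps, with exponents $e_i'$, say.

Doing this for all $p\mid D$ gives a sublattice $L'$ with a form $\langle\,,\rangle'$ such that $\langle v_p,L_p'\rangle'=\Z_p$ for every $p$. Choose $s\in\{1,2\}$ so that $Q'(x)=\langle x,x\rangle'/s$ is integral and primitive, and put $n'=2n/(s\prod p^{j_p})$. Then $Q'$ and $n'$ satisfy the hypotheses of Proposition~\ref{prop:smooth}. Any representation of $n'$ by $Q'$ is a representation of $n$ by $Q$. It remains to show that
\begin{equation}\label{eq:13}
N'^6D'^3(n',N')^4\prod_p p^{j_p}\ll D^{13}.
\end{equation}
Apart from $O(1)$ when $p=2$, the exponent of $p$ on the left is at most $j+10\max e_i'+3\sum e_i'$. There are three cases.

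If $j<e_3$, then $\max e_i'=e_3-j$ and $\sum e'_i\leq E+j$, so the exponent is at most $10e_3+3E\leq13E$.

If $j=e_3$ and $E\geq2$, then $e_3'=0$ and $e_1',e_2'\leq1$, so the exponent is at most $E+16\leq13E$.

If $j=e_3=E=1$, then $(e_1',e_2',e_3')=(1,1,0)$. The condition $\langle v_p,L_p'\rangle'=\Z_p$ then forces $p\nmid n'$, and the exponent is $1+6+6=13$. This proves \eqref{eq:13}.
\end{proof}

\section{Background}\label{sec:back}

We begin with integral weight; see \cite{IK} for the standard facts. We have $\#H_\kappa(M)\ll M^{1+\ep}$. The normalized Hecke eigenvalues $\lambda_f(n)$ are real and satisfy Deligne's bound. For $\chi$ as in Theorem~\ref{thm:cubic}, $L(s,f\times\chi)$ denotes the $L$-function of the newform attached to the twist. Its level divides $\lcm(M,q^2)$, and
\begin{equation}\label{eq:pos}
L(\tfrac12,f\times\chi)\geq0,\qquad M^{-\ep}\ll L(1,\ad f)\ll M^\ep ;
\end{equation}
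see \cite{Guo} and \cite{HL}. Each local factor of these two values lies between positive absolute constants.

Apply the Petersson formula at level $M$ to a basis of eigenforms for the Hecke operators prime to $M$. For $(mn,M)=1$ it reads
\begin{equation}\label{eq:pet}
\sum_{f\in H_\kappa(M)}\omega_f\lambda_f(m)\lambda_f(n)=\one_{m=n}+2\pi i^{-\kappa}\sum_{M\mid c}\frac{S(m,n;c)}cJ_{\kappa-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{equation}
The weight $\omega_f$ is a sum of nonnegative terms over the oldclass of $f$. The term coming from $f$ itself gives $\omega_f\gg M^{-1-\ep}$.

We need two estimates involving Dirichlet characters. The first is the fourth moment bound
\begin{equation}\label{eq:fourth}
\sum_{\substack{\psi\bmod u\\ \text{primitive}}}\int_{-T}^T|L(\tfrac12+\ep+i\tau,\psi)|^4\,d\tau\ll(uT)^{1+\ep}\qquad(u,T\geq1).
\end{equation}
The second is the theorem of Conrey and Iwaniec \cite[Lemma~13.1]{CI}: for an odd prime $p$ and a nonprincipal character $\psi\bmod p$,
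\begin{equation}\label{eq:CI}
\sum_{u,v\bmod p}\Big(\frac{uv(u+1)(v+1)}p\Big)\psi(uv-1)\ll p .
\end{equation}

We turn to half-integral weight, following Waldspurger \cite{W1,W2,W3}. A form $g\in S_k^\flat(N,\eta)$ lifts to a genuine cusp form $\varphi_g$ on the metaplectic cover of $\SL_2(\A)$. For the invariant probability measure we have $\|\varphi_g\|^2\ll\|g\|^2/N$. This gives an orthogonal decomposition
\[
S_k^\flat(N,\eta)=\bigoplus_\sigma V_\sigma,\qquad V_\sigma\cong\bigotimes_vV_{\sigma,v},
\]
over irreducible cuspidal representations $\sigma$ orthogonal to the elementary theta series. Here $V_{\sigma,\infty}$ is the line of lowest weight $k$. The space $V_{\sigma,p}$ consists of the vectors that transform by a certain character under the preimage of the group $K_0(N)_p\subseteq\SL_2(\Z_p)$.

By Shimura \cite{Sh}, Niwa \cite{Ni}, and Cipra \cite{Ci}, the Hecke eigenvalues on $V_\sigma$ away from $N$ are those of a newform $f_\sigma$ of weight $2k-1$, character $\eta^2$, and level dividing $N$.

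Let $\mathbf e=\prod\mathbf e_v$ be the standard character of $\A/\Q$, and let $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Put
\[
\ell_n(\varphi)=\int_{\A/\Q}\varphi(u(x))\,\mathbf e(-nx)\,dx .
\]
Suppose that $\ell_n\neq0$ on $\sigma$. Then the theta lift $\pi$ of $\sigma$ to $\PGL_2$ with respect to $\mathbf e(n\,\cdot)$ is cuspidal, and $\pi$ determines $\sigma$. It is generated by the twist of $f_\sigma$ by
\begin{equation}\label{eq:twist}
\bar\eta\cdot\Big(\frac{(-1)^{k-1/2}4n}{\cdot}\Big).
\end{equation}
Each $\pi_p$ is tempered by Deligne's theorem. The local correspondence preserves temperedness, so each $\sigma_p$ is tempered as well.

Finally, let $\varphi=\otimes\varphi_v\in\sigma$ be unramified outside $S=\{\infty\}\cup\{p\mid nN\}$. The main theorem of \cite{Qiu} (see also \cite[Theorem~4.1]{BM}) states that
\begin{equation}\label{eq:qiu}
\frac{|\ell_n(\varphi)|^2}{\|\varphi\|^2}=\frac{\zeta^S(2)L^S(\frac12,\pi)}{2L^S(1,\ad\pi)}\prod_{v\in S}I_v,\qquad
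I_v=\int_{\Q_v}\frac{(\sigma_v(u(x))\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)}\,\mathbf e_v(-nx)\,dx .
\end{equation}
The Fourier transform defining $I_v$ is taken in the sense of distributions, and away from $0$ it is a smooth function. By the product formula we may use the standard Haar measures.

\section{An estimate for norms of theta series}\label{sec:norm}

As in \cite{B1,Wai}, we expand the theta series at each cusp. We then count pairs of vectors of equal length by passing to their sum and difference.

\begin{theorem}\label{thm:norm}
If $Q$ and $Q'$ are primitive ternary forms in the same genus, then
\[
\|\theta_Q-\theta_{Q'}\|^2\ll N^{1+\ep}D^{-\frac12}.
\]
\end{theorem}

Let $L=\Z^3$ and $\langle x,y\rangle=x^tAy$ as before, and write $|x|^2=\langle x,x\rangle$. For $\delta\mid N$ put
\[
\Lambda=\Lambda_\delta=L+\delta L^*,\qquad D_\delta=[\Lambda:L].
\]
The covolume of $\Lambda$ is $V=\sqrt D/D_\delta$. All inner products in $\Lambda$ lie in $N^{-1}\Z$.

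\begin{lemma}\label{lem:pairs}
The number of pairs $y,y'\in\Lambda$ with $0<|y|=|y'|\leq R$ is $\ll N^\ep\delta V^{-1}R(1+R)^4$.
\end{lemma}

\begin{proof}
Let $\mu_1\leq\mu_2\leq\mu_3$ be the successive minima of $\Lambda$. On $\Lambda^*=L^*\cap\delta^{-1}L$ the form takes values in $\delta^{-1}\Z$. By transference $\mu_3\ll\sqrt\delta$, and so
\begin{equation}\label{eq:min}
\mu_1^{-1}\ll\delta/V,\qquad(\mu_1\mu_2)^{-1}\ll\delta/V .
\end{equation}
Let $d_1\mid d_2\mid d_3$ be the elementary divisors of $A$, so that $d_1\leq2$ and $N\in\{d_3,2d_3\}$. Then $D_\delta=\prod d_i/(d_i,\delta)\leq2d_2N/\delta$, whence $V\geq\delta/2N$. Let $s>0$ generate the group $\langle\Lambda,\Lambda\rangle$. Since $\delta L^*\subseteq\Lambda$, we have $s\leq\delta^2/d_3$. Therefore
\begin{equation}\label{eq:scale}
s/V\leq4\delta .
\end{equation}

The number of pairs with $y'=\pm y$ is $\ll R/\mu_1+R^2/\mu_1\mu_2+R^3/V$, which is acceptable by \eqref{eq:min}. For any other pair, $y+y'$ and $y-y'$ are nonzero multiples of orthogonal primitive vectors $u$ and $w$.

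By symmetry we may assume that $|u|\asymp U$ and $|w|\asymp W$ with $U\leq W\ll R$. There are $O(N^\ep(1+R))$ such dyadic ranges, and necessarily $UW\gg\mu_1\mu_2$. Each pair $(u,w)$ arises from $O(R^2/UW)$ pairs $(y,y')$.

Write $\langle u,\Lambda\rangle=g(u)\Z$ with $g(u)>0$. The plane lattice $\Lambda\cap u^\perp$ has covolume $V|u|/g(u)$. It therefore contains $O(1+W^2g(u)/UV)$ primitive vectors of length $O(W)$. The number of primitive $u$ is $\ll1+U^2/\mu_1\mu_2+U^3/V$. So each dyadic range contributes
\begin{equation}\label{eq:range}
\ll\frac{R^2}{\mu_1\mu_2}+\frac{R^3}V+\frac{R^3}{VU^2}\sum_ug(u).
\end{equation}

Since $u$ is primitive and $u/g(u)\in\Lambda^*\subseteq N^{-1}\Lambda$, the integer $Ng(u)$ divides $N^2$. Thus $g(u)$ takes $O(N^\ep)$ values. Fix one of them, say $g$. The corresponding vectors $u$ lie in $\Lambda\cap g\Lambda^*$, whose nonzero vectors have length at least $\sqrt g$. This lattice has index at least $g/s$ in $\Lambda$, because some $y_0\in\Lambda$ satisfies $\langle\Lambda,y_0\rangle=s\Z$. Hence there are $\ll U^2/g+U^3s/gV$ such vectors. By \eqref{eq:scale} we get $U^{-2}\sum_ug(u)\ll N^\ep(1+R\delta)$, and the lemma follows from \eqref{eq:min} and \eqref{eq:range}.
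\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ with $c>0$, and put $\delta=(c,N)$. Poisson summation gives
\[
\theta_Q(\gamma z)=\Big(\frac{cz+d}{ic}\Big)^{\frac32}D^{-\frac12}\sum_{y\in L^*}G(y)\,e\Big(Q(y)\Big(z+\frac dc\Big)\Big),
\]
where $G(y)=\sum_{x\in L/cL}e\big((aQ(x)+\langle x,y\rangle)/c\big)$. Differencing, we find that
\[
|G(y)|^2=c^3\sum_{h\in(L\cap cL^*)/cL}e\Big(\frac{aQ(h)+\langle h,y\rangle}c\Big).
\]
The summand is a character of a group of order $[L^*:\Lambda_\delta]$. If it is trivial, then $\langle h,2y\rangle\in c\Z$ for all $h\in L\cap cL^*$, which means that $2y\in\Lambda_\delta$. So only $y\in\frac12\Lambda_\delta$ occur, each with a coefficient of absolute value at most $D_\delta^{-1/2}$. The term $y=0$ depends only on the genus, and it cancels in $\theta_Q-\theta_{Q'}$.

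Cover $\Gamma_0(N)\backslash\mathcal H$ by the strips of height at least $\sqrt3/2$ at the cusps. The cusps with $(c,N)=\delta$ have total width at most $N/\delta$. By Parseval's identity in each strip, $\|\theta_Q-\theta_{Q'}\|^2$ is bounded by a constant times
\[
\sum_{\delta\mid N}\frac N{\delta D_\delta}\sum_{\substack{y,y'\in\Lambda_\delta\\|y|=|y'|\neq0}}\int_{\sqrt3/2}^\infty e^{-\pi|y|^2v/2}\,\frac{dv}{\sqrt v},
\]
plus the same expression for $Q'$. The integral is $\ll|y|^{-1}e^{-|y|^2}$, and $|y|\geq N^{-1/2}$. By Lemma~\ref{lem:pairs} the inner sum is $\ll N^\ep\delta/V=N^\ep\delta D_\delta D^{-1/2}$, as required.
\end{proof}

\section{The cubic moment at arbitrary level}\label{sec:cubic}

We now prove Theorem~\ref{thm:cubic}. By positivity we may assume that $8\mid M$. Put
\[
P=8\prod_{p\mid M,\ p>2}p,\qquad C=\lcm(M,q^2),
\]
and let $\xi$ be the character modulo $P$ induced by $\chi$. A quantity is \emph{negligible} if it is $O(M^{-a})$ for every fixed $a$. A function of one or several variables is \emph{flat} if $x^j\partial^jW(x)\ll_jM^{\ep(1+|j|)}$ for all multi-indices $j$.

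\begin{proposition}\label{prop:off}
Let $w_1,w_2,w_3$ be flat and supported in $[\frac12,2]$. Suppose that
\[
\tfrac12\leq X_1=X_2\leq C^{\frac12}M^\ep,\qquad\tfrac12\leq X_3\leq M^{O(1)}.
\]
Put $X=X_1X_2X_3$ and $w(\mathbf n)=\prod w_i(n_i/X_i)$. Then
\[
\mathcal O:=X^{-\frac12}\sum_{\mathbf n}w(\mathbf n)\xi(n_1n_2n_3)\sum_{M\mid c}\frac{S(n_1n_2,n_3;c)}cJ_{\kappa-1}\Big(\frac{4\pi\sqrt{n_1n_2n_3}}c\Big)\ll M^\ep .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Write $L_f=L(\frac12,f\times\chi)$, and let $L_f^*$ be the same value with the Euler factors at $p\mid M$ removed. By \eqref{eq:pos} we have $0\leq L_f\ll M^\ep L_f^*$. Put
\[
S_f(w,Y)=Y^{-\frac12}\sum_n\lambda_f(n)\xi(n)w(n/Y).
\]

The approximate functional equation expresses $L_f$ as a smooth sum of length at most $C^{1/2}M^\ep$. Write its variable as $n_0n$ with $n_0\mid M^\infty$ and $(n,M)=1$. Insert a smooth dyadic partition of unity in $n$, with weight $w_0$, and discard the negligible ranges. Now write the cutoff as a Mellin integral on $\re s=\ep$. The sum over $n_0$, the conductor, and the root number then contribute only a factor $O(M^\ep)$. By Cauchy--Schwarz,
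\[
L_f^2\ll M^\ep\sum_{\substack{Y\leq C^{1/2}M^\ep\\ \text{dyadic}}}\int_{|\tau|\leq M^\ep}|S_f(w_{0,\tau},Y)|^2\,d\tau+M^{-100},
\]
where $w_{0,\tau}(x)=w_0(x)x^{-\frac12-\ep-i\tau}$ does not depend on $f$. Since $L_f^*\geq0$ and $\omega_f\gg M^{-1-\ep}$, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_f\omega_fL_f^*\,|S_f(w_{0,\tau},Y)|^2\ll M^\ep .
\end{equation}

Let $\rho$ be smooth, equal to $1$ on $[0,1]$, and zero on $[2,\infty)$. A contour shift shows that, for a large constant $a$,
\[
L_f^*=\sum_n\frac{\lambda_f(n)\xi(n)}{\sqrt n}\rho\Big(\frac n{M^a}\Big)+O(M^{-100}).
\]
We split this sum into $O(\log M)$ pieces $S_f(w_3,X_3)$. In $|S_f(w_{0,\tau},Y)|^2$ we use the relation $\lambda_f(n_1)\lambda_f(n_2)=\sum_{d\mid(n_1,n_2)}\lambda_f(n_1n_2/d^2)$. The left side of \eqref{eq:goal} becomes a sum over $X_3$ and over $d\leq2Y$ prime to $M$ of
\[
d^{-1}X^{-\frac12}\sum_{\mathbf n}w(\mathbf n)\xi(n_1n_2n_3)\sum_f\omega_f\lambda_f(n_1n_2)\lambda_f(n_3),\qquad X_1=X_2=Y/d.
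\]
Apply \eqref{eq:pet}. The diagonal $n_3=n_1n_2$ contributes $O(d^{-1}M^\ep)$. By Proposition~\ref{prop:off}, so do the Kloosterman sums.
\end{proof}

It remains to prove Proposition~\ref{prop:off}. By Weil's bound and $J_{\kappa-1}(x)\ll x$, we may restrict to $c\leq M^{O(1)}$. Insert a smooth dyadic partition of unity $w_0(c/U)$, and apply Poisson summation modulo $c$ to $\mathbf n$. Each piece becomes
\begin{equation}\label{eq:poisson}
\mathcal O(U)=\sum_{M\mid c}\frac{w_0(c/U)}{c^2}\sum_{\bm\in\Z^3}H(\bm;c)K(\bm;c),
\end{equation}
where
\begin{align}
H(\bm;c)&=\frac1{c^2}\,e\Big(\frac{-m_1m_2m_3}c\Big)\sum_{\mathbf a\bmod c}\xi(a_1a_2a_3)S(a_1a_2,a_3;c)\,e\Big(\frac{\mathbf a\cdot\bm}c\Big),\label{eq:H}\\
K(\bm;c)&=X^{-\frac12}e\Big(\frac{m_1m_2m_3}c\Big)\int_{\R^3}w(\mathbf x)J_{\kappa-1}\Big(\frac{4\pi\sqrt{x_1x_2x_3}}c\Big)e\Big(\frac{-\bm\cdot\mathbf x}c\Big)d\mathbf x.\notag
\end{align}
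We treat the arithmetic factor first. Let $\psi_0$ be the principal character modulo $P$.

\begin{lemma}\label{lem:H}
Let $c=Pr$. Then $H(\bm;c)=0$ unless $(m_3,r)=1$. Moreover:
\begin{enumerate}
\item[(a)] If $m_1m_2m_3=0$, then $H(\bm;c)\ll P^{-2}\prod_i(m_i,P)$, and $H(\bm;c)=0$ unless $(r,P)\mid4$.
\item[(b)] Suppose that $m_1m_2m_3\neq0$, and fix the signs of the $m_i$. Write $|m_i|=d_il_i$ and $r=d_4l_4$, with $d_i\mid P^\infty$ and $(l_i,P)=1$. Then
\[
H(\bm;c)=\one_{(l_3,l_4)=1}\sum_{\psi\bmod P}\gamma_\bd(\psi)\,\psi(l_1l_2l_3)\bar\psi(l_4),
\]
with coefficients satisfying
\begin{equation}\label{eq:gamma}
\gamma_\bd(\psi)\ll M^\ep\,\frac{(d_1,d_2,d_3,P)}{\sqrt{\cond\psi}},\qquad
\sum_{\bd:\ M\mid Pd_4}\frac{|\gamma_\bd(\psi_0)|}{d_1d_2d_3d_4}\ll M^\ep\,\frac PC .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Opening the Kloosterman sum and summing over $a_3$ and then $a_1$ gives
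\[
\sum_{\mathbf a\bmod c}S(a_1a_2,a_3;c)\,e(\mathbf a\cdot\bm/c)=c^2e(m_1m_2m_3/c)\one_{(m_3,c)=1}.
\]
Write $\xi(a)=\sum_{b\bmod P}\hat\xi(b)e(ab/P)$, and apply this identity with $\bm+r\mathbf b$ in place of $\bm$. We obtain $H(\bm;c)=\one_{(m_3,r)=1}h(\bm,r)$, where
\begin{gather*}
h(\bm,r)=\sum_{\substack{\mathbf b\bmod P\\(m_3+rb_3,P)=1}}\hat\xi(b_1)\hat\xi(b_2)\hat\xi(b_3)\,e\big(F(\mathbf b)/P\big),\\
F(\mathbf b)=b_1m_2m_3+m_1b_2m_3+m_1m_2b_3+r(m_1b_2b_3+b_1m_2b_3+b_1b_2m_3)+r^2b_1b_2b_3.
\end{gather*}
Let $P_p$ and $\xi_p$ be the $p$-parts of $P$ and $\xi$, and let $h_p$ be the same sum formed with these. The Chinese remainder theorem gives $h(\bm,r)=\prod_{p\mid P}h_p(\bm,c/P_p)$.

For units $u_i$, substitute $b_1\mapsto b_1\bar u_2\bar u_3$, and similarly for $b_2$ and $b_3$. Since $\xi_p$ is real, this shows that
\begin{equation}\label{eq:inv}
h_p\big((u_1m_1,u_2m_2,u_3m_3),u_1u_2u_3s\big)=h_p(\bm,s).
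\end{equation}
Hence the expansion in (b) exists, and $|\gamma_\bd(\psi)|$ is bounded by a product of local multiplicative Fourier coefficients. Clearly $h_2\ll1$. We now evaluate $h_p(\bm,s)$ in three cases.

\emph{Case 1: $P_p\mid s$.} Here $p=2$ is allowed. The sum factors, and Fourier inversion gives
\[
h_p(\bm,s)=\xi_p(m_1m_2m_3)^2=\one_{p\nmid m_1m_2m_3}.
\]

\emph{Case 2: $p\nmid2s$ and $p\mid m_1m_2m_3$.} By \eqref{eq:inv} we may take $s=1$. Then $h_p$ is given by \eqref{eq:H} with $c=p$ and $\xi=\xi_p$, which is symmetric in the $m_i$. Say $p\mid m_1$. The substitution $a_1\mapsto a_1\bar a_2\bar a_3$ gives
\[
h_p=p^{-2}\Big(\sum_{a\bmod p}\xi_p(a)e(a/p)\Big)^2S(0,m_2;p)S(0,m_3;p).
\]
So $|h_p|\leq p^{-2}\prod_i(m_i,p)$, and $h_p$ depends only on which of the $m_i$ are divisible by $p$. Cases 1 and 2 prove (a).

\emph{Case 3: $p\nmid2sm_1m_2m_3$.} By \eqref{eq:inv} we have $h_p=\phi(y)$, where $y=m_1m_2m_3\bar s$ and $\phi(y)=h_p((1,1,1),\bar y)$. Replace $\mathbf b$ by $y\mathbf b$, put $u=1+b_2$ and $v=1+b_3$, and sum over $b_1$. This gives
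\[
\phi(y)=\sum_{u,v\bmod p}\xi_p(uv)\hat\xi_p(u-1)\hat\xi_p(v-1)\,e\big(y(uv-1)/p\big).
\]
Let $\tilde\phi(\psi)=\frac1{p-1}\sum_{y\not\equiv0}\phi(y)\bar\psi(y)$. If $\xi_p$ is principal, then $\sum_b|\hat\xi_p(b)|\leq2$. Hence $\tilde\phi(1)\ll1$, and $\tilde\phi(\psi)\ll p^{-1/2}$ for $\psi\neq1$ by the size of Gauss sums. If $\xi_p$ is quadratic, then
\[
\phi(y)=\frac{\xi_p(-1)}p\sum_{u,v}\xi_p\big(uv(u+1)(v+1)\big)\,e\big(y(uv-1)/p\big).
\]
For $\psi\neq1$, \eqref{eq:CI} gives $\tilde\phi(\psi)\ll p^{-1/2}$. For $\psi=1$, the sum over $y$ equals $p\one_{uv\equiv1}-1$. The character sum over $uv\equiv1$ is $-\xi_p(-1)$, and the sum over all $u,v$ is $1$. So $\tilde\phi(1)\ll p^{-1}$ when $p\mid q$.

In Cases 1 and 2 only the trivial character modulo $p$ occurs. The first bound in \eqref{eq:gamma} follows.

The second sum in \eqref{eq:gamma} is bounded by a product over $p\mid P$. Let $p^\alpha\|M$ with $p$ odd. The terms with $p\mid d_4$ contribute $O(p^{1-\max(\alpha,2)})$. Terms with $p\nmid d_4$ occur only if $\alpha=1$. Of these, Case 2 contributes $O(p^{-2})$, while Case 3 contributes $O(p^{-1})$ if $p\mid q$ and $O(1)$ otherwise. The factor at $2$ is $O(2^{-\alpha})$, where $2^\alpha\|M$. Each factor is thus at most a constant times the $p$-part of $P/C$.
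\end{proof}

\begin{lemma}\label{lem:dual}
Let $W(\bm,c)$ be flat and supported on $|m_i|\asymp B_i$ and $c\asymp U$, where $1\ll B_i,U\leq M^{O(1)}$. Put $B=B_1B_2B_3$. Then
\begin{equation}\label{eq:d0}
\sum_{\bm,\ M\mid c}H(\bm;c)W(\bm,c)\ll M^\ep\Big(\sqrt{BU}+\frac{BU}C\Big)
\end{equation}
and
\begin{equation}\label{eq:d1}
\sum_{\bm,\ M\mid c}H(\bm;c)W(\bm,c)\,e\Big(\frac{m_1m_2m_3}c\Big)\ll M^\ep\Big(B+U+\frac{U^2}C\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix the signs of the $m_i$ and use Lemma~\ref{lem:H}(b). In the Dirichlet series
\[
\sum H(\bm;Pr)\,|m_1|^{-s_1}|m_2|^{-s_2}|m_3|^{-s_3}r^{-s_4},
\]
taken over $M\mid Pr$, the character $\psi$ contributes
\[
\mathcal Z_\psi(\mathbf s)=\frac{L(s_1,\psi)L(s_2,\psi)L(s_3,\psi)L(s_4,\bar\psi)}{L(s_3+s_4,\psi_0)}\sum_{\bd:\ M\mid Pd_4}\frac{\gamma_\bd(\psi)}{d_1^{s_1}d_2^{s_2}d_3^{s_3}d_4^{s_4}}.
\]
For $\re s_i\geq\frac12$, the sum over $\bd$ converges absolutely and is $\ll M^\ep(\cond\psi)^{-1/2}$ by \eqref{eq:gamma}. Let $\mathbf s_\tau=\mathbf s+i\tau(1,1,1,-1)$. Suppose that $\re s_i=\frac12+\ep$, $|s_i|\leq M^\ep$, and $1\leq T\leq M^{O(1)}$. Then H\"older's inequality and \eqref{eq:fourth} give
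\begin{equation}\label{eq:Z}
\sum_{\psi\bmod P}\int_{-T}^T|\mathcal Z_\psi(\mathbf s_\tau)|\,d\tau\ll M^\ep\sqrt P\,T .
\end{equation}

In \eqref{eq:d0} we estimate the contribution of $\psi_0$ trivially. By \eqref{eq:gamma} it is $\ll M^\ep B(U/P)(P/C)$. For the other characters we apply Mellin inversion to $W$ in the variables $|m_i|$ and $r$, and move the contours to $\re s_i=\frac12+\ep$. There the Mellin transform is $\ll M^\ep\sqrt{BU/P}$, and it decays rapidly once some $|s_i|$ exceeds $M^\ep$. By \eqref{eq:Z} with $T=M^\ep$, these characters contribute $O(M^\ep\sqrt{BU})$. This proves \eqref{eq:d0}.

For \eqref{eq:d1} put $T=B/U$. If $T\leq M^{10\ep}$, the exponential is flat and we apply \eqref{eq:d0}. Otherwise let $y=|m_1m_2m_3|/c\asymp T$. On this range write
\[
e(\pm y)=\int\beta(\tau)y^{-i\tau}\,d\tau,
\]
where $\beta$ is the Mellin transform of a smooth dyadic truncation of $e(\pm y)$. By stationary phase $\beta(\tau)\ll T^{-1/2}$, and the range outside $|\tau|\asymp T$ is negligible.

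We shift contours as before, now including $\psi_0$. Its poles have $|s_i|\asymp T$, where the Mellin transform of $W$ is negligible. By \eqref{eq:Z} the sum is
\[
\ll M^\ep\sqrt{BU/P}\cdot T^{-\frac12}\sqrt P\,T=M^\ep B.\qedhere
\]
\end{proof}

The analytic factor is the one studied in \cite[\S8]{CI} and \cite[\S8]{Y}. Put $Z=\sqrt X/U$.

\begin{lemma}\label{lem:K}
Up to a negligible error in \eqref{eq:poisson}, the following hold with $W$ flat.
\begin{enumerate}
\item[(a)] If $Z\leq M^{10\ep}$, we may restrict to $|m_i|\leq M^{O(\ep)}U/X_i$, and
\[
K(\bm;c)=XU^{-1}e(m_1m_2m_3/c)W(\bm,c).
\]
\item[(b)] If $Z>M^{10\ep}$, we may restrict to $|m_i|\asymp\sqrt X/X_i$, and
\[
K(\bm;c)=U^2X^{-\frac12}W(\bm,c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $x^jJ^{(j)}_{\kappa-1}(x)\ll x(1+x)^j$ and integration by parts.

For (b), write $J_{\kappa-1}(4\pi x)=\sum_\pm x^{-1/2}e(\pm2x)V_\pm(x)$, where $V_\pm$ is flat for $x\geq1$. The phase in the integral is then $(\pm2\sqrt{x_1x_2x_3}-\bm\cdot\mathbf x)/c$. Integration by parts lets us assume that $\pm m_i\asymp\sqrt X/X_i$ for all $i$.

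The only critical point is $(m_2m_3,m_1m_3,m_1m_2)$. The phase there equals $-m_1m_2m_3/c$, which cancels the exponential in front of the integral. After rescaling $x_i$ by $X_i$, the Hessian is $Z$ times a bounded matrix with determinant of size $1$. Stationary phase with parameters \cite{KPY} gives $X^{1/2}Z^{-1/2}Z^{-3/2}$ times a flat function.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:off}]
In case (b) of Lemma~\ref{lem:K} we have $B\asymp\sqrt X\geq U$. The condition $1\leq|m_3|\ll\sqrt X/X_3$ forces $X_3\ll X_1X_2$, so $\sqrt X\ll CM^\ep$. By \eqref{eq:d0},
\[
\mathcal O(U)\ll M^\ep X^{-\frac12}\Big(\sqrt{BU}+\frac{BU}C\Big)\ll M^\ep .
\]

In case (a) we have $X\ll U^2M^\ep$. Split the terms with $m_1m_2m_3\neq0$ into smooth dyadic ranges. In each range $B\ll M^\ep U^3/X$, and $m_3\neq0$ forces $X_3\ll UM^\ep$. By \eqref{eq:d1}, the range contributes
\[
\ll M^\ep\frac X{U^3}\Big(B+U+\frac{U^2}C\Big)\ll M^\ep\Big(1+\frac{X_1X_2}C\cdot\frac{X_3}U\Big)\ll M^\ep .
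\]

There remain the terms with $m_1m_2m_3=0$ in case (a). Since $M/P$ divides $r$, Lemma~\ref{lem:H}(a) shows that these vanish unless $M\leq4P$. In that event $C\ll P^2$, so $X_1=X_2\ll PM^\ep$. We use the bound in Lemma~\ref{lem:H}(a) together with $\sum_{0<|m|\leq x}(m,P)\ll xP^\ep$. As $U\gg P$, the terms with $m_3\neq0$ contribute
\[
\ll M^\ep\frac X{U^3}\cdot\frac UP\cdot\frac U{X_3}\Big(1+\frac U{PX_1}\Big)=M^\ep\Big(\frac{X_1X_2}{UP}+\frac{X_2}{P^2}\Big)\ll M^\ep .
\]
If $m_3=0$, then $r=1$ and $U\asymp P$. These terms contribute
\[
\ll M^\ep\frac X{U^3}\cdot\frac1P\Big(P+\frac U{X_1}\Big)^2\ll M^\ep\frac X{U^2}\ll M^\ep .
\]
Summing over the $O(\log M)$ values of $U$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:coeff}}\label{sec:proof}

We first bound the local integrals in \eqref{eq:qiu}. No explicit description of $\sigma_p$ or of the vector is required.

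\begin{lemma}\label{lem:local}
Suppose that $\ell_n\neq0$ on $\sigma$. Let $p^\nu\|n$ and $p^\alpha\|N$. For every nonzero $\varphi_p\in V_{\sigma,p}$,
\[
0\leq I_p\leq2(\nu+4)^2p^{\min(\nu,\alpha)} .
\]
\end{lemma}

\begin{proof}
Take $\varphi_p$ of norm $1$, and let $\Phi(x)=(\sigma_p(u(x))\varphi_p,\varphi_p)$. This function is positive definite. So $\Phi(x)=\int\mathbf e_p(ax)\,d\mu(a)$ for a probability measure $\mu$ on $\Q_p$, and $I_p$ is the density of $\mu$ at $n$.

The vector $\varphi_p$ is an eigenvector for the diagonal matrices with unit entries. Hence $\Phi(y^2x)=\Phi(x)$ for $y\in\Z_p^\times$, and the density of $\mu$ is constant on $n\Z_p^{\times2}$. This set has measure at least $p^{-\nu}/8$, so $I_p\leq8p^\nu$.

The density is in particular constant on $n+p^{\nu+3}\Z_p$, which gives
\[
I_p=\int_{|x|_p\leq p^{\nu+3}}\Phi(x)\,\mathbf e_p(-nx)\,dx .
\]
The translates of $\varphi_p$ under the preimage of $\SL_2(\Z_p)$ span a space of dimension at most $[\SL_2(\Z_p):K_0(N)_p]\leq2p^\alpha$. Since $\sigma_p$ is tempered, the theorem of Cowling, Haagerup, and Howe \cite[Theorem~2]{CHH} bounds $|\Phi(x)|$ by this dimension times Harish-Chandra's function $\Xi(u(x))$. For $|x|_p=p^j\geq1$ we have $\Xi(u(x))\leq(2j+1)p^{-j}$. Therefore
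\[
I_p\leq2p^\alpha\sum_{j=0}^{\nu+3}(2j+1)=2p^\alpha(\nu+4)^2.\qedhere
\]
\end{proof}

Let $b_\sigma$ be the norm of the functional $g\mapsto a_g(n)$ on $V_\sigma$, and suppose that $b_\sigma\neq0$. By uniqueness of local Whittaker functionals, this functional is a pure tensor. Its norm is therefore attained at a pure tensor $g$ with $\|g\|=1$.

Let $\varphi$ be the right translate of $\varphi_g$ by $\operatorname{diag}(n^{-1/2},n^{1/2})$ at the real place. Then
\[
|\ell_n(\varphi)|^2=e^{-4\pi}n^{-1}|a_g(n)|^2 .
\]
A change of variables shows that $nI_\infty$ depends only on $k$. Let $\chi$ be the primitive character inducing \eqref{eq:twist}. It is real, it does not depend on $\sigma$, and its conductor divides $8Nt$. From \eqref{eq:qiu}, \eqref{eq:pos}, and Lemma~\ref{lem:local} we obtain
\begin{equation}\label{eq:wald}
b_\sigma^2\ll\frac{(n,N)}N\,L(\tfrac12,f_\sigma\times\chi)\,(nN)^\ep .
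\end{equation}

Distinct $\sigma$ with $b_\sigma\neq0$ have distinct theta lifts, and so give distinct forms $f_\sigma\in H_{2k-1}(N)$. By H\"older's inequality and Theorem~\ref{thm:cubic} with $M=8Nt$,
\[
\sum_{f\in H_{2k-1}(N)}L(\tfrac12,f\times\chi)\ll N^{\frac23+\ep}\Big(\sum_{f\in H_{2k-1}(8Nt)}L(\tfrac12,f\times\chi)^3\Big)^{\frac13}\ll Nt^{\frac13}(nN)^\ep .
\]
For any $g\in S_k^\flat(N,\eta)$, Cauchy--Schwarz and \eqref{eq:wald} now give
\[
|a_g(n)|^2\leq\|g\|^2\sum_\sigma b_\sigma^2\ll\|g\|^2(n,N)\,t^{\frac13}(nN)^\ep ,
\]
which is Theorem~\ref{thm:coeff}. \qed

\begin{remark}
If $\eta$ is not real, the twists $f_\sigma\times\bar\eta$ have trivial character and level dividing $N\cond\eta$. There are still $O(N^{1+\ep})$ of them. The same proof then gives Theorem~\ref{thm:coeff} with an extra factor $(\cond\eta)^{1/6}$.
\end{remark}

\end{document}
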